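# The sample complexity of efficiently learning Gaussian location mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** A mixture of $k$ identity-covariance Gaussians in $\mathbb R^d$ can be learned to total variation $\varepsilon$ from $\tilde\Theta(kd/\varepsilon^2)$ samples if running time is ignored. We study how many samples an efficient algorithm needs. For arbitrary means and weights, we give algorithms that use $O(k^2d/\varepsilon^2)$ samples, plus a term independent of $d$, and run in time polynomial in $d$. Under a bipartite planted clique conjecture, we show that polynomial-time density estimators need $k^2d/\varepsilon^2$ samples, up to logarithmic factors. In Hellinger distance both bounds become $k^2d/\varepsilon^4$. The algorithms are a nonlinear form of the reduction to regression that Cai, Ma and Wu introduced for sparse PCA.

## 1. Introduction

Let $\phi$ be the standard Gaussian density in the relevant dimension. Let $\mathcal G_{k,d}$ be the class of densities
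$$p(x)=\sum_{j=1}^k w_j\,\phi(x-\mu_j),\qquad x\in\mathbb R^d,$$
with no condition on the weights or on the size or separation of the means. We write $\mathrm{TV}(p,q)=\frac12\|p-q\|_1$ and $h^2(p,q)=\frac12\int(\sqrt p-\sqrt q)^2$, so that $h^2\le \mathrm{TV}$.

A learner may output an *evaluator* (a program computing a probability density) or a *sampler*. It is *proper* if it outputs a member of $\mathcal G_{k,d}$. We treat real arithmetic, elementary functions, singular value decompositions and Gaussian sampling as exact. Throughout, $k\ge2$, $\varepsilon\le 1/2$ and $\ell=\log(k/\varepsilon)$. The letters $c,C$ denote absolute constants.

### 1.1 Previous results

Without computational limits, $\tilde\Theta(kd/\varepsilon^2)$ samples are necessary [1] and sufficient [2] in total variation. The known algorithms with running time polynomial in $d$ compare with ours as follows.

| | Means | Samples | Time | Output |
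|---|---|---|---|---|
| Acharya et al. [1] | arbitrary | $O(k^9d\log^2 d/\varepsilon^4)$ | $\mathrm{poly}(d)(k/\varepsilon)^{O(k^2)}$ | proper |
| Diakonikolas, Kane [7] | arbitrary | $\mathrm{poly}(dk/\varepsilon)+(k/\varepsilon)^{O(\log^2k)}$ | the same | evaluator |
| He, Cheng [12] | norm $\le R$ | $C_{k,R}\,d/\varepsilon^2$ | polynomial, exponent $2^{O(k)}$ | proper |
| Do, Dao [8] | arbitrary | $\mathrm{poly}(dk/\varepsilon)$ | $\mathrm{poly}(dk/\varepsilon)$ | sampler |
| **Theorem 1** | arbitrary | $O(k^2(d+\ell)/\varepsilon^2)$ | $\mathrm{poly}(d)(k/\varepsilon)^{O(k^2)}$ | proper |
| **Theorem 2** | arbitrary | $O(k^2d/\varepsilon^2)+(k/\varepsilon)^{O(\log^2k)}$ | $\mathrm{poly}(d)(k/\varepsilon)^{O(\log^2k)}$ | evaluator |

The bound of He and Cheng also holds in Hellinger distance. It answers a question of Doss, Wu, Yang and Zhou [9] for fixed $k$ and $R$.

These results leave two questions open. Can an efficient learner attain $d/\varepsilon^2$ when the means are unrestricted? Can it attain the statistical optimum $kd/\varepsilon^2$? We answer the first positively, and the second negatively under a planted clique conjecture.

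### 1.2 New results

**Theorem 1.** There is a proper learner for $\mathcal G_{k,d}$ that uses $O(k^2(d+\ell)/\varepsilon^2)$ samples, runs in time $\mathrm{poly}(d)\,(k/\varepsilon)^{O(k^2)}$, and has total variation error at most $\varepsilon$ with probability at least $0.9$. The same holds if the common covariance is $\sigma^2I$ with $\sigma$ unknown.

**Theorem 2.** Suppose that for all $m\le 2k^2$ and $\delta>0$, some algorithm learns an evaluator for $\mathcal G_{k,m}$ to total variation $\delta$ with probability $0.99$. Suppose its sample size, running time and evaluation time are at most $T(k,\delta)$. Put $T'=(k/\varepsilon)^C+3T(k,(\varepsilon/k)^C)$. Then an evaluator for $\mathcal G_{k,d}$ can be learned to total variation $\varepsilon$, with probability $0.9$, from
$$O(k^2d/\varepsilon^2)+T'$$
samples in time $\mathrm{poly}(d,T')$. In particular, one can take $T'=(k/\varepsilon)^{O(\log^2k)}$.

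The last sentence uses [7, Theorem 2]. That algorithm learns $\mathcal G_{k,m}$ to total variation $\delta$ with $\mathrm{poly}(mk/\delta)+(k/\delta)^{O(\log^2k)}$ samples and time, and outputs an explicit Gaussian mixture with more than $k$ components.

For the lower bound, consider an $N\times d$ matrix of independent fair bits. In the *planted* model, a random $s\times r$ submatrix is overwritten with ones. Its column set is uniform. Its row set is either uniform (the *plain* model) or contains one uniform row from each of $s$ consecutive blocks of $N/s$ rows (the *partite* model).

**Hypothesis** (Brennan and Bresler [3, §2], where the two versions are called BPC and $k$-BPC). If $N$ and $d$ are polynomially related, $s=o(\sqrt N)$ and $r=o(\sqrt d)$, then no randomized polynomial-time test detects the planting with type I plus type II error at most $1/2$ for all large $d$.

We read the hypothesis in the model of computation above, with efficiently computable parameter sequences.

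**Theorem 3.** Fix $a,\eta>0$. Let $k=k(d)$ and $\varepsilon=\varepsilon(d)\le10^{-8}$ satisfy $k/\varepsilon\le d^a$. Assume either the partite hypothesis and $k\ge3$, or the plain hypothesis and $k\ge3\log(kd/\varepsilon)$. Then no polynomial-time learner achieves $h^2\le\varepsilon$ with probability $2/3$, for all large $d$ and all $p\in\mathcal G_{k,d}$, in either of these cases:

* **(a)** it outputs an evaluator and uses $n\le k^2d/(\varepsilon^2\log^{11}d)$ samples;
* **(b)** it outputs a sampler and uses $n\le d\,(k/\varepsilon)^{2-\eta}/\log^{11}d$ samples.

The same therefore holds for the guarantee $\mathrm{TV}\le\varepsilon$. Under the partite hypothesis, (a) holds even if all means have norm $O(\sqrt{\log d})$.

Under the partite hypothesis, the theorems have three consequences.

1. **The efficient sample complexity in high dimension.** Let $k\ge3$, let $\varepsilon$ be below a small constant, and suppose $\log^2k\cdot\log(k/\varepsilon)\le c\log d$. Up to powers of $\log d$, the sample complexity of learning an evaluator in polynomial time is $k^2d/\varepsilon^2$ for $\mathrm{TV}\le\varepsilon$ and $k^2d/\varepsilon^4$ for $h\le\varepsilon$. This range includes $k=\exp(\log^{1/4}d)$, where the logarithms are $k^{o(1)}$.
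2. **The statistical optimum is out of reach.** No learner with running time $\mathrm{poly}(dk/\varepsilon)$ attains $\tilde O(kd/\varepsilon^2)$ samples, even if it only outputs a sampler.
3. **Bounded means are essential in [12].** Take $k=3$, $n\le\mathrm{poly}(d)$ and radius of order $\sqrt{\log d}$. The usual entropy bound gives a minimax Hellinger rate $\tilde O(\sqrt{d/n})$. The best polynomial-time rate is $(d/n)^{1/4}$, up to logarithms.

The lower bound is conditional, and outside the range in item 1 our upper bounds are not polynomial-time. By Theorem 2, a version of [8] that outputs an evaluator would give $O(k^2d/\varepsilon^2)+\mathrm{poly}(k/\varepsilon)$ samples in fully polynomial time.

### 1.3 Ideas and credit

Cai, Ma and Wu [4, §3] turn a crude principal subspace into an optimal one. They regress the data on the crude scores and take the span of the coefficients. To do so they form two copies $X\pm\tilde Z$ of the data, which share their latent variables and have independent noise.

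We use both steps. We regress on the *posterior probabilities of the components* given the crude scores. The two copies let us compute a space that nearly contains these posteriors without learning the components.

PCA for mixtures goes back to Vempala and Wang [14]. He and Cheng [12] showed that after PCA only terms of first order in the missed directions need correcting. They do this with exponentially many Hermite features, whose variance grows with $R$. The two copies also appear in [8], for a different purpose. Our trimming step is a ridge version of the outlier removal in [10].

The first step of our lower bound uses the Gaussianization of [13] and a rotation in the spirit of [3]. A threshold of order $k^2d$ also appears in low-degree lower bounds for clustering [11], which is a different task.

## 2. Reduction to regression

Write $\Pi_U$ for the orthogonal projection onto a subspace $U$, and put $p_U=\sum_jw_j\phi(\cdot-\Pi_U\mu_j)$. The goal of this section is a small subspace $U$ with $\mathrm{TV}(p,p_U)\le C\varepsilon$.

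The *PCA space* of a sample is the top-$k$ right singular space of the uncentred data matrix. If $d\le k$ it is $\mathbb R^d$.

**Lemma 4.** Let $V$ be the PCA space of $n\ge k^2d/\varepsilon^2$ samples, of which $n_j$ come from component $j$. Then
$$\mathbb E\sum_jn_j\|\Pi_{V^\perp}\mu_j\|^2\le C\varepsilon n .$$

*Proof.* Assume $d>k$ and condition on the labels. Let $\bar x_j$ be the means of the $k_0\le k$ nonempty classes. The within-class scatter matrix is a standard Wishart matrix with $n-k_0$ degrees of freedom. Hence
$$X^\top X=A+(n-k_0)I+E,\qquad A=\sum_jn_j\bar x_j\bar x_j^\top,\qquad \mathbb E\|E\|\le C\sqrt{nd}.$$
Among $k$-dimensional spaces, $V$ maximizes $\operatorname{tr}\Pi_V(A+E)$. Comparing with a space that contains the range of $A$ gives $\operatorname{tr}\Pi_{V^\perp}A\le2k\|E\|$. Therefore
$$\sum_jn_j\|\Pi_{V^\perp}\mu_j\|^2\le4k\|E\|+2\sum_jn_j\|\bar x_j-\mu_j\|^2 .$$
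The right side has expectation at most $Ck\sqrt{nd}+2kd\le C\varepsilon n$. ∎

Fix an integer $D\le k^2$ and take two independent samples, each of size
$$n\ge(k^2d+kD\ell)/\varepsilon^2. \tag{1}$$
Let $V$ and $V'$ be their PCA spaces. Denote the second sample by $X_1,\dots,X_n$ and its hidden labels by $J_1,\dots,J_n$. Put
$$Y_i=\Pi_VX_i,\qquad\theta_j=\Pi_V\mu_j,\qquad\nu_j=\mu_j-\theta_j.$$
Given $V$, the $Y_i$ have density $p_0=\sum_jw_j\phi(\cdot-\theta_j)$ on $V$. The posterior probabilities are $\pi_j(y)=w_j\phi(y-\theta_j)/p_0(y)$. Let $\boldsymbol\pi_j=(\pi_j(Y_i))_{i\le n}\in\mathbb R^n$.

Call a random subspace $L\subset\mathbb R^n$ *admissible* if $\dim L\le D$ and $L$ is a function of the first sample, the $Y_i$, and randomness independent of both samples. It may depend on $p$. Call $L$ *accurate* if
$$\sum_j\operatorname{dist}(\boldsymbol\pi_j,L)^2\le\gamma n,\qquad\gamma=(\varepsilon/k)^5 .$$

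**Procedure Refine$(L)$.**

1. Let $F$ be a matrix whose columns are an orthonormal basis of $L$, with rows $f_1,\dots,f_n$. Set $\Omega=[n]$ and $\beta=D\ell/(\varepsilon n)$. Write $G=\sum_{i\in\Omega}f_if_i^\top$.
2. While some $i\in\Omega$ has $f_i^\top(G+\varepsilon I)^{-1}f_i>\beta$, delete it from $\Omega$ and update $G$.
3. Output $U=V+V'+\operatorname{rowspace}\big(\sum_{i\in\Omega}f_iX_i^\top\big)$. Thus $\dim U\le 2k+D$.

**Proposition 5.** Let $L$ be admissible. The probability that $L$ is accurate and $\mathrm{TV}(p,p_U)>C\varepsilon$ is at most $0.01$.

*Proof.* We apply Markov's inequality eight times, each with failure probability $0.001$.

**Step 1: the components that matter.** Let $\tau=(\varepsilon/k)^4$. Let $S$ be the set of $j$ that have $w_j\ge\tau$ and appear at least $nw_j/2$ times in the first sample. By the Chernoff bound,
$$\mathbb E\sum_{j\notin S}w_j\le k\tau+\sum_jw_je^{-nw_j/8}\le k\tau+3k/n .$$
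By this, Lemma 4 and Markov's inequality, we may fix a first sample for which
$$\sum_{j\in S}w_j\|\nu_j\|^2\le C\varepsilon,\qquad\sum_{j\notin S}w_j\le Ck(\tau+1/n). \tag{2}$$
Define the regression function $m(y)=\sum_{j\in S}\pi_j(y)\nu_j$. Jensen's inequality gives $\int\|m\|^2p_0\le C\varepsilon$. Let $M$ be the $n\times d$ matrix with rows $\Pi_{U^\perp}m(Y_i)$. By Markov's inequality,
$$\|M\|_F^2\le \sum_i\|m(Y_i)\|^2\le C\varepsilon n. \tag{3}$$

**Step 2: trimming.** The determinant of $G+\varepsilon I$ starts at $(1+\varepsilon)^{\dim L}$ and never falls below $\varepsilon^{\dim L}$. Each deletion multiplies it by at most $1-\beta\le e^{-\beta}$. So at most $D\log(1+1/\varepsilon)/\beta\le\varepsilon n$ indices are deleted.

For the final $\Omega$ and $G$, let $Q$ be the matrix whose $i$th column is $(G+\varepsilon I)^{-1/2}f_i\,\mathbf 1\{i\in\Omega\}$. Then $QQ^\top\preceq I$, each column of $Q$ has squared norm at most $\beta$, and the rows of $QX$ lie in $U$.

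Let $v=Fz\in L$, and let $v_\Omega$ be its restriction to $\Omega$. Since $x^2/(x+\varepsilon)\ge x-\varepsilon$ for $x\ge0$,
$$\|Qv\|^2=z^\top G^2(G+\varepsilon I)^{-1}z\ge\|v_\Omega\|^2-\varepsilon\|v\|^2. \tag{4}$$

**Step 3: the regression error.** Put
$$r_j=\Pi_{U^\perp}\mu_j=\Pi_{U^\perp}\nu_j,\qquad Z_i=\Pi_{V^\perp}(X_i-\mu_{J_i}),\qquad\xi_i=\mathbf 1\{J_i\in S\}\nu_{J_i}-m(Y_i).$$
Then
$$\Pi_{U^\perp}X_i=\Pi_{U^\perp}\big(m(Y_i)+Z_i+\xi_i\big)+\mathbf 1\{J_i\notin S\}\,r_{J_i}.$$
Let $Z$ and $\Xi$ have rows $Z_i$ and $\xi_i$. Since $QX\Pi_{U^\perp}=0$,
$$\|QM\|_F\le\|QZ\|_F+\|Q\Xi\|_F+\sqrt\beta\sum_{i:J_i\notin S}\|r_{J_i}\|. \tag{5}$$

Condition on the $Y_i$ and on the auxiliary randomness. By admissibility, $Q$ is then fixed. The $Z_i$ are independent standard Gaussians in $V^\perp$, and the $\xi_i$ are independent and centred. Hence
$$\mathbb E\|QZ\|_F^2\le Dd,\qquad\mathbb E\|Q\Xi\|_F^2\le\beta n\sum_{j\in S}w_j\|\nu_j\|^2\le CD\ell .$$
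Both bounds are $O(\varepsilon^2n)$ by (1).

For the last term of (5), note that $\|r_j\|\le\|\Pi_{V'^\perp}\mu_j\|$ because $V'\subset U$. Apply Cauchy–Schwarz, and then Markov's inequality with (2) and Lemma 4. The square of the term is at most
$$\beta\cdot\#\{i:J_i\notin S\}\cdot\sum_i\|\Pi_{V'^\perp}\mu_{J_i}\|^2\le C\beta\, k(n\tau+1)\,\varepsilon n=CkD\ell(n\tau+1).$$
This is $O(\varepsilon^2n)$ by (1) and $kD\ell\tau\le\varepsilon^3$. Altogether, $\|QM\|_F\le C\varepsilon\sqrt n$.

**Step 4: the empirical residual.** Suppose $L$ is accurate. Since $M=\sum_{j\in S}\boldsymbol\pi_jr_j^\top$,
$$\|(I-\Pi_L)M\|_F\le\sqrt{\gamma n}\,\Big(\sum_{j\in S}\|\nu_j\|^2\Big)^{1/2}\le C\sqrt{\gamma n\varepsilon/\tau}\le C\varepsilon\sqrt n .$$
Apply (4) to the columns of $\Pi_LM$ and use (3):
$$\|M_\Omega\|_F\le\|QM\|_F+\sqrt\varepsilon\,\|M\|_F+2\|(I-\Pi_L)M\|_F\le C\varepsilon\sqrt n .$$
At most $\varepsilon n$ rows were deleted, so
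$$\frac1n\sum_i\|\Pi_{U^\perp}m(Y_i)\|\le\frac{\|M_\Omega\|_F}{\sqrt n}+\frac{\sqrt{\varepsilon n}\,\|M\|_F}{n}\le C\varepsilon. \tag{6}$$

**Step 5: the population residual.** Let
$$\Delta=\sup_{\|u\|\le1}\Big(\int|\langle u,m\rangle|\,p_0-\frac1n\sum_i|\langle u,m(Y_i)\rangle|\Big).$$
Symmetrization and the contraction inequality give $\mathbb E\Delta\le2(\int\|m\|^2p_0/n)^{1/2}$. By Markov's inequality, $\Delta\le C\sqrt{\varepsilon/n}$.

Let $g\sim N(0,I_d)$, and let $u_g$ be the projection of $\Pi_{U^\perp}g$ onto $\operatorname{span}(\nu_1,\dots,\nu_k)$. Then $\mathbb E_g\|u_g\|\le\sqrt k$, and $\mathbb E_g|\langle u_g,m(y)\rangle|=\sqrt{2/\pi}\,\|\Pi_{U^\perp}m(y)\|$ for every $y$. Averaging over $g$ and using (6) gives
$$\int\|\Pi_{U^\perp}m\|\,p_0\le C\varepsilon+C\sqrt k\,\Delta\le C\varepsilon. \tag{7}$$

**Step 6: total variation.** Write $x=(y,z)\in V\times V^\perp$. The $j$th components of $p$ and $p_U$ are $\phi(y-\theta_j)\phi(z-\nu_j)$ and $\phi(y-\theta_j)\phi(z-\Pi_U\nu_j)$. Taylor's formula gives
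$$\int\big|\phi(z-\nu)-(1+\langle\nu,z\rangle)\phi(z)\big|\,dz\le\|\nu\|^2/2 .$$
Apply this to both components for each $j\in S$. Since $\nu_j-\Pi_U\nu_j=r_j$, the first-order terms differ in total by $p_0(y)\langle\Pi_{U^\perp}m(y),z\rangle\phi(z)$. By (2) and (7),
$$\|p-p_U\|_1\le2\sum_{j\notin S}w_j+\sum_{j\in S}w_j\|\nu_j\|^2+\int\|\Pi_{U^\perp}m\|\,p_0\le C\varepsilon .\qquad∎$$

In the next two sections we obtain error $C\varepsilon$. Rescaling $\varepsilon$ then gives the theorems.

## 3. Proof of Theorem 1

Take $D=k$, $n=\lceil k^2(d+\ell)/\varepsilon^2\rceil$, and four independent samples of size $n$.

**A list of candidates.** Let $W$ be a subspace of dimension at most $3k$, and let $\delta\le1/2$. Let $y_1,\dots,y_n$ be the projections onto $W$ of a sample independent of $W$. Put $\vartheta_j=\Pi_W\mu_j$ and $a_j=w_j\phi(\cdot-\vartheta_j)$.

Choose $\rho=O(\sqrt{k+\log(n/\delta)})$ so that a standard Gaussian in $W$ has norm above $\rho$ with probability at most $\delta/(100n)$. Greedily pick a maximal subset of the $y_i$ with pairwise distances above $2\rho$. If it has more than $k$ points, return the empty list. Otherwise, list all families of at most $k$ functions $\tilde w\,\phi(\cdot-\tilde\vartheta)$, where

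* $\tilde w\le2$ is a positive multiple of $\delta/k$, and
* $\tilde\vartheta$ lies in a $(\delta/k)$-net of the balls of radius $3\rho$ around the picked points.

The list has $(k\rho/\delta)^{O(k^2)}\le n\,(k/\delta)^{O(k^2)}$ members, because $(\log n)^b\le b^bn$.

With probability $0.99$, every $y_i$ is within $\rho$ of its own projected mean, and then at most $k$ points are picked. Let $I$ be the set of $j$ such that $\vartheta_j$ is within $\rho$ of some $y_i$. On this event $I$ contains every label in the sample. The list then contains a family $(\tilde a_j)_{j\in I}$ whose weights and means are within $\delta/k$ of the true ones. Put $\tilde a_j=0$ for $j\notin I$. Since $|\log\phi(y-\tilde\vartheta_j)-\log\phi(y-\vartheta_j)|\le(\delta/k)(1+\|y-\vartheta_j\|)$,
$$\sum_{j\in I}|a_j-\tilde a_j|(y)\le e(y):=\sum_j\phi(y-\vartheta_j)\Big[\big(w_j+\tfrac\delta k\big)\exp\big(\tfrac\delta k(1+\|y-\vartheta_j\|)\big)-w_j\Big]. \tag{8}$$
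The envelope $e$ does not depend on the $y_i$, and $\int e\le C\delta$.

**Finding $L$.** Build the list with $W=V$, $y_i=Y_i$ and $\delta=c\gamma$. For each family put $\tilde\pi_j=\tilde a_j/\sum_l\tilde a_l$, and let $L$ be the span of the vectors $(\tilde\pi_j(Y_i))_i$. For the family in (8), at each sample point $y=Y_i$,
$$\sum_j|\pi_j-\tilde\pi_j|(y)\le\frac{2\sum_j|a_j-\tilde a_j|(y)}{p_0(y)}\le\frac2{p_0(y)}\Big(e(y)+\sum_ja_j(y)\mathbf 1\{\|y-\vartheta_j\|>\rho\}\Big).$$
The right side has mean at most $C\delta$, and $|\pi_j-\tilde\pi_j|\le1$. So for small $c$, some $L$ in the list is accurate with probability $0.98$.

The member of the list that minimizes $\sum_j\operatorname{dist}(\boldsymbol\pi_j,L)^2$ is admissible, so Proposition 5 applies to it. Run Refine on every member. With probability $0.97$, one of the outputs $U$ has $\mathrm{TV}(p,p_U)\le C\varepsilon$. All outputs have dimension at most $3k$.

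**Fitting.** For each $U$, build the list with $W=U$, the third sample and $\delta=\varepsilon$. Normalize the weights of each family and regard it as a member of $\mathcal G_{k,d}$. The labels absent from the third sample have expected total weight $\sum_jw_j(1-w_j)^n\le k/n\le\varepsilon$. By (8), with probability $0.95$ overall, some candidate is within $C\varepsilon$ of $p$.

**Selection.** There are $\mathcal M\le n^2(k/\varepsilon)^{O(k^2)}$ candidates. Apply the minimum distance estimate [5, Ch. 6] to the fourth sample, estimating the probabilities of the Scheffé sets by simulation. This takes time $\mathrm{poly}(\mathcal M,n,d)$. With probability $0.99$ it returns a candidate whose error is at most three times the smallest error plus $C\sqrt{\log(2\mathcal M)/n}$. This is $O(\varepsilon)$.

**Unknown variance.** Among $k+1$ extra samples, two share a component. So with probability $0.99$, one of the numbers $\|X_a-X_b\|/\sqrt{2d}$ is within a factor $10^3$ of $\sigma$. Geometric grids around these numbers give $\mathrm{poly}(n,d)$ scales, one of which has relative error at most $c/(nd)$. After division by that scale, the whole data set is within total variation $0.01$ of a sample from a unit-variance mixture. Run the learner at every scale, and select among the outputs with one more sample of size $n$. ∎

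## 4. Proof of Theorem 2

We now find an accurate $L$ without enumeration. Assume $d>k$, condition on the first sample, and identify $V$ with $\mathbb R^k$.

For $Y\sim p_0$ and an independent $\tilde Z\sim N(0,I_k)$, put $Y^\pm=Y\pm\tilde Z$, as in [4]. Given the label $j$, the two copies are independent and have the density $g_j$ of $N(\theta_j,2I)$. Each copy has density $g=\sum_jw_jg_j$, and the pair has density
$$K(y,y')=\sum_jw_jg_j(y)g_j(y')=2^{-k}\,p_0\big(\tfrac{y+y'}2\big)\,\phi\big(\tfrac{y-y'}2\big). \tag{9}$$
Put $u_j=\sqrt{w_j}\,g_j/g$, $u=(u_1,\dots,u_k)$ and $\kappa=K/(g\otimes g)$. Then
$$\int u_j^2\,g\le1,\qquad\kappa(y,y')=\langle u(y),u(y')\rangle,\qquad\pi_j(Y)=\frac{u_j(Y^+)u_j(Y^-)}{\kappa(Y^+,Y^-)}. \tag{10}$$
So the densities determine a kernel of rank at most $k$, and products of its sections give the numerators of the posteriors. The next lemma shows that approximate densities suffice.

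**Lemma 6.** There are $t,1/\delta\le(k/\varepsilon)^C$ with the following property. Suppose we are given evaluators $\hat K,\hat g$, independent of the second sample, with $\|\hat K-K\|_1\le\delta$ and $\|\hat g-g\|_1\le\delta$. Then from $t$ further samples we can compute, in polynomial time, an admissible $L$ with $D=k^2$ that is accurate with probability $0.99$.

*Proof.* Choose, in this order,
$$\zeta=\frac{c\gamma}k,\qquad B=\frac{k^2}{\zeta^2},\qquad\lambda=\frac{\zeta^2}k,\qquad t=\Big\lceil\frac{B^2k}{\lambda^2\zeta}\Big\rceil,\qquad\delta^{1/4}=\frac{\lambda^2\zeta^3}{B^2t}.$$
From the further samples obtain independent anchors $y_1,\dots,y_t\sim g$. Define
$$\psi(y)=t^{-1/2}\big(\kappa(y,y_s)\big)_{s\le t},\qquad\Phi=\frac{\psi(Y^+)\otimes\psi(Y^-)}{\kappa(Y^+,Y^-)+\zeta}\in\mathbb R^{t^2}.$$
Define $\hat\psi$ and $\hat\Phi$ in the same way from $\hat\kappa=\hat K/(\hat g\otimes\hat g)$, which we set to $0$ where the denominator vanishes.

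Form the two copies of every $Y_i$. Let $\hat H$ be the matrix with rows $\hat\Phi_i\mathbf 1\{\|\hat\Phi_i\|\le B\}$, and let $L$ be its top-$k^2$ left singular space. This $L$ is admissible. We show that it is accurate.

**Step 1: the plug-in error.** Consider the following errors:

* $|\hat g/g-1|$ at the points $Y^\pm$ and $y_s$;
* $|\hat K-K|/(g\otimes g)$ at the pairs $(Y^\pm,y_s)$;
* $|\hat K/K-1|$ at $(Y^+,Y^-)$.

Each has mean at most $\delta$. Also $\mathbb E\,\kappa(Y^\pm,y_s)=1$. So outside an event of probability $Ct\delta^{1/4}$, all these errors are at most $\delta^{3/4}$ and all $\kappa(Y^\pm,y_s)\le\delta^{-1/4}$.

In that case $\|\psi(Y^\pm)\|\le\delta^{-1/4}$ and $\|\hat\psi(Y^\pm)-\psi(Y^\pm)\|\le C\delta^{1/2}$. The denominators of $\hat\Phi$ and $\Phi$ have ratio $1+O(\delta^{3/4})$. Hence
$$\|\hat\Phi-\Phi\|\le C\delta^{1/4}/\zeta\le1. \tag{11}$$

Let $\chi$ be the indicator that (11) holds and $\|\hat\Phi\|\le B$. By (10), $\mathbb E\|\psi(Y^\pm)\|^2\le k^2$, so $\mathbb E\|\Phi\|\le k^2/\zeta$. Therefore
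$$\mathbb P(\chi=0)\le Ct\delta^{1/4}+2k^2/(\zeta B)\le C\zeta. \tag{12}$$

Let $H$ be the matrix with rows $\chi_i\Phi_i$. We have $\psi=\Gamma u$, where $\Gamma$ is the $t\times k$ matrix with rows $u(y_s)/\sqrt t$. So $H$ has rank at most $k^2$. The Eckart–Young theorem gives $\|(I-\Pi_L)H\|_F\le2\|\hat H-H\|_F$. Thus
$$\mathbb E\|(I-\Pi_L)H\|_F^2\le Cn\big(\delta^{1/2}/\zeta^2+B^2t\delta^{1/4}\big)\le Cn\lambda^2\zeta. \tag{13}$$

**Step 2: the anchors nearly span $u$.** Let $\Sigma=\Gamma^\top\Gamma$ and
$$\tilde u=(\Sigma+\lambda I)^{-1}\Gamma^\top\psi=u-\lambda(\Sigma+\lambda I)^{-1}u .$$
Then $\tilde u_j=\langle c_j,\psi\rangle$ for vectors $c_j$ with $\|c_j\|^2\le1/\lambda$. Put $x(y)=u(y)^\top(t\Sigma+t\lambda I)^{-1}u(y)$, so that $\|u-\tilde u\|^2\le\lambda t\,x$.

Let $y_0\sim g$ be one more independent point. By the Sherman–Morrison formula,
$$\frac{x(y_0)}{1+x(y_0)}=u(y_0)^\top\Big(\sum_{s=0}^tu(y_s)u(y_s)^\top+t\lambda I\Big)^{-1}u(y_0).$$
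The $t+1$ quantities of this form are exchangeable and sum to at most $k$. Hence $\mathbb E\min(x(y_0),1)\le2k/t$. So the anchors satisfy $\int\min(x,1)\,g\le400k/t$ on an event $\mathcal A$ of probability at least $0.995$.

On $\mathcal A$ we have $\int_{x>1}g\le Ck/t$ and $\int_{x\le1}\|u-\tilde u\|^2g\le Ck\lambda$. With $\int u_j^2g\le1$ and $k\lambda\le1$, the second bound gives
$$\iint_{\{x\le1\}^2}(u_j\otimes u_j-\tilde u_j\otimes\tilde u_j)^2\,g\otimes g\le Ck\lambda. \tag{14}$$

**Step 3: the posteriors.** Put $\tilde\pi_j=\langle c_j\otimes c_j,\Phi\rangle$, so that $|\chi\tilde\pi_j|\le2B/\lambda$. By (10), at the pair $(Y^+,Y^-)$,
$$\pi_j-\tilde\pi_j=\frac{\zeta\pi_j+u_j\otimes u_j-\tilde u_j\otimes\tilde u_j}{\kappa+\zeta}.$$
This pair has density $\kappa\cdot(g\otimes g)$, and $\kappa/(\kappa+\zeta)^2\le1/\zeta$. Split into three cases: $\chi=0$; $\chi=1$ with both $x(Y^\pm)\le1$; and the rest. Using (12) and (14),
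$$\mathbb E\big[\mathbf 1_{\mathcal A}(\pi_j-\chi\tilde\pi_j)^2\big]\le C\zeta+C\,\frac{\zeta^2+k\lambda}{\zeta}+C\,\frac{B^2}{\lambda^2}\cdot\frac kt\le C\zeta .$$
Finally,
$$\operatorname{dist}(\boldsymbol\pi_j,L)\le\|\boldsymbol\pi_j-H(c_j\otimes c_j)\|+\lambda^{-1}\|(I-\Pi_L)H\|_F .$$
With (13), this gives $\mathbb E\big[\mathbf 1_{\mathcal A}\sum_j\operatorname{dist}(\boldsymbol\pi_j,L)^2\big]\le Ck\zeta n=Cc\gamma n$. For small $c$, Markov's inequality completes the proof. ∎

*Proof of Theorem 2.* If $d\le k$, use the assumed algorithm directly. Otherwise take $D=k^2$ and the least $n$ satisfying (1).

Run the assumed algorithm on fresh samples of $Y$ and of $Y^+/\sqrt2$. Both laws belong to $\mathcal G_{k,k}$. By (9) and rescaling, this gives $\hat K$ and $\hat g$ as in Lemma 6. That lemma and Proposition 5 yield $U$ with $\dim U\le2k^2$ and $\mathrm{TV}(p,p_U)\le C\varepsilon$.

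Run the algorithm a third time on fresh samples of $\Pi_UX$, obtaining a density $q$ on $U$. Output $q(\Pi_Ux)\,\phi(\Pi_{U^\perp}x)$. The law $p_U$ is the product of the law of $\Pi_UX$ and a standard Gaussian on $U^\perp$, so the output is within $\varepsilon$ of $p_U$. The total failure probability is at most $0.05$. ∎

## 5. Proof of Theorem 3

We turn the input matrix into a Gaussian with a rare distant cluster. We then hide this cluster among others that we generate ourselves. The learner cannot tell which cluster came from the input, so it must learn that one too. Notation in this section is local, and implied constants may depend on $a$ and $\eta$.

**Parameters.** Let $\Lambda=\log(kd/\varepsilon)\asymp\log d$.

* Let $c_*=1$ in the partite case and $c_*=\lceil\Lambda\rceil$ in the plain case. Put $k'=\lfloor(k-1)/(2c_*)\rfloor\ge k/(4c_*)$.
* Let $w$ be the power of two in $[10^5\varepsilon/k',\,2\cdot10^5\varepsilon/k')$. Then $k'w\le0.002$.
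* In case (a) put $t=2$ and $\rho=1$. In case (b) fix an integer $t\ge\max(2,8a,4/\eta)$ and put $\rho=(k/\varepsilon)^{2/t}\le d^{1/4}$.
* Put $R^2=100t\Lambda\rho$, $\beta=1/(10\sqrt\Lambda)$ and $r=\lfloor\sqrt d/\Lambda\rfloor$.
* Let $m$ be the largest power of two not exceeding $\beta^2r/R^2$. Put $b=m/w$, $s=\lfloor b/\Lambda\rfloor$ and $N=sb$.
* Put $n'=\lceil\Lambda/w\rceil$ and $T=\Lambda^2k/\varepsilon$.

Then $m\to\infty$, $r=o(\sqrt d)$, $s=o(\sqrt N)$, and
$$N\asymp\frac d{w^2\rho^2\Lambda^7}\gtrsim\frac{k^2d}{\varepsilon^2\rho^2\Lambda^9},\qquad N\le e^{2\Lambda}.$$
So the hypothesis applies to $(N,d,s,r)$. Suppose a learner as in (a) or (b) exists. Its sample size $n$ satisfies
$$c_*(n+n')=o(N). \tag{15}$$

**Step 1: from a biclique to a rare cluster.** Let $f_1$ be the density of $N(\beta,1)$ conditioned to be at most $3\sqrt\Lambda$. For large $d$ we have $f_1\le2\phi$, so $f_0=2\phi-f_1$ is a density. Replace each bit $z$ of the input by an independent draw from $f_z$, using rejection sampling.

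A fair bit becomes exactly $N(0,1)$. A planted bit becomes $N(\beta,1)$ up to total variation $e^{-4\Lambda}$. These errors sum to $o(1)$.

Split the rows into consecutive groups of size $m$, and multiply each group by an orthogonal Hadamard matrix with entries $\pm m^{-1/2}$. Under the null, the rows are still independent $N(0,I_d)$ vectors. In the planted model, given the planted sets, they are independent Gaussians with covariance $I_d$ and means $i\mu$, where
$$\mu=\beta m^{-1/2}\,\mathbf 1_{\text{planted columns}},\qquad R\le\|\mu\|\le\sqrt2R .$$
Here $i$ is an integer, and $|i|$ is at most the number of planted rows in the group.

Call the instance *regular* if no group has more than $c_*$ planted rows. In the partite case this always holds, because $m$ divides $b$. In the plain case $sm/N=w$, so it fails with probability at most $Nw^{c_*+1}\le e^{-4\Lambda}=o(1/k)$.

Let $P_1$ be the average of the $N$ row distributions. Write $P_1=(1-\alpha_1)\phi+S_1$, where $S_1$ has mass $\alpha_1$ and collects the components with nonzero mean. Always $\alpha_1\le sm/N=w$. A given planted row shares its group with probability at most $w$, and a group with exactly one planted row has $m$ nonzero means. By Markov's inequality,
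$$\mathbb P(\alpha_1\ge w/2)\ge1-2w\ge0.996. \tag{16}$$

Permute the rows at random and keep $n+n'$ of them. For an urn of $N$ balls in $v$ colours, the laws of $n''$ draws with and without replacement differ in $L^1$ by at most $2vn''/N$ [6, Theorem 4]. A regular instance has at most $2c_*+1$ distinct means. By (15), we may therefore treat the kept rows as independent draws from $P_1$, at a cost of $o(1)$ in total variation. Hold out the last $n'$ of them.

**Step 2: hiding the cluster.** Generate $k'-1$ independent planted row and column sets, and compute the corresponding $(S_l,\alpha_l,\mu_l)$ for $2\le l\le k'$. Put $\mu_1=\mu$. In the planted model these $k'$ triples are independent and identically distributed. Define
$$p=\Big(1-\frac12\sum_{l=1}^{k'}\alpha_l\Big)\phi+\frac12\sum_{l=1}^{k'}S_l=\frac12P_1+\frac12\Big[\Big(1-\sum_{l\ge2}\alpha_l\Big)\phi+\sum_{l\ge2}S_l\Big].$$
The first form is symmetric in the triples. The second lets us draw $n$ samples from $p$ using at most $n$ samples from $P_1$.

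With probability $1-o(1)$ all $k'$ instances are regular, and then $p$ has at most $1+2c_*k'\le k$ components. Run the learner on the $n$ samples and call its output $q$. With probability at least $2/3-o(1)$, we have $h^2(p,q)\le\varepsilon$.

**Step 3: a test function.** From $q$ we compute a function $f\ge0$ with $\int f\phi\le1$. Put $\mathcal E=\{f\le T\}$. For the analysis we also define a set $\mathcal F$, symmetric in the triples. We show that in the planted model, with probability at least $2/3-o(1)$,
$$p(\mathcal E\cap\mathcal F)\le14\varepsilon\qquad\text{and}\qquad S_1(\mathcal F^c)=o(w). \tag{17}$$

*Case (a).* Take $f=q/\phi$ and $\mathcal F=\{p\ge4T\phi\}$. On $\mathcal E\cap\mathcal F$ we have $q\le p/4$, so $(\sqrt p-\sqrt q)^2\ge p/4$. Hence $p(\mathcal E\cap\mathcal F)\le8h^2(p,q)$.

A component of $S_1$ has a mean $v$ with $\|v\|\ge R$, and has weight at least $1/(2N)$ in $p$. A draw $x$ from it satisfies $\langle v,x\rangle-\|v\|^2/2\ge R^2/4$ with probability at least $1-e^{-R^2/32}$. In that case $p(x)/\phi(x)\ge e^{R^2/4}/(2N)\ge4T$. This proves (17).

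*Case (b).* Take
$$\mathcal F=\big\{x:\ \|x\|\le d,\ \max_l|\langle\mu_l,x\rangle|/\|\mu_l\|\ge R/2\big\}.$$
For a regular instance, Gaussian tail bounds give $S_1(\mathcal F^c)=o(w)$.

Let $\Psi(x)$ be the vector of orthonormal Hermite polynomials of degree at most $t$, and let
$$\mathcal K=\{\Psi^\top A\Psi:\ A\succeq0,\ \operatorname{tr}A\le1\}.$$
This is the set of sums of squares $f$ of degree at most $2t$ with $\int f\phi\le1$. Draw polynomially many points from $q$, with empirical measure $\hat q$, and put
$$J(f)=\int_{\|x\|\le d}\min\{f/(2T),1\}\,d\hat q .$$
As a function of $A$, this is concave with a polynomial Lipschitz constant. So projected subgradient ascent finds, in polynomial time, an $f\in\mathcal K$ that maximizes $J$ to within $\varepsilon$.

Compare $f$ with
$$f^*(x)=\frac1{k'(2t)^t}\sum_l\frac{\langle\mu_l,x\rangle^{2t}}{\|\mu_l\|^{2t}}\in\mathcal K .$$
On $\mathcal F$ we have $f^*\ge(R^2/(8t))^t/k\ge2T/\varepsilon$. Replacing $f$ by $(1-\varepsilon)f+\varepsilon f^*$ raises the integrand of $J$ by at least $1/2$ on $\mathcal E\cap\mathcal F$, and lowers it by at most $\varepsilon$ elsewhere. Hence $\hat q(\mathcal E\cap\mathcal F)\le4\varepsilon$.

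The sets $\{f\le T\}\cap\mathcal F$ with $f\in\mathcal K$ have VC dimension at most $(d+1)^{2t}$. So polynomially many draws ensure $q(\mathcal E\cap\mathcal F)\le5\varepsilon$ with probability $1-o(1)$. Every set $\mathcal B$ satisfies $p(\mathcal B)\le2q(\mathcal B)+4h^2(p,q)$. This proves (17).

**Step 4: the test.** Declare "planted" if $f(x)>T$ for some held-out row $x$.

Under the null, the held-out rows are standard Gaussian and independent of $f$. By Markov's inequality, the type I error is at most $n'/T=o(1)$.

In the planted model, the joint law of $f$ and the triples is invariant under permutations of the triples. So is the event $\mathcal S=\{p(\mathcal E\cap\mathcal F)\le14\varepsilon\}$. On $\mathcal S$ we have $\sum_lS_l(\mathcal E\cap\mathcal F)\le28\varepsilon$. Therefore
$$\mathbb E\big[\mathbf 1_{\mathcal S}\,S_1(\mathcal E\cap\mathcal F)\big]\le28\varepsilon/k'\le3\cdot10^{-4}\,w .$$
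The probability that $\mathcal S$ holds and $S_1(\mathcal E\cap\mathcal F)>w/8$ is thus at most $0.003$. Combining this with (16) and (17), with probability at least $0.65$ for large $d$,
$$P_1(f>T)\ge w/2-w/8-o(w)\ge w/4 .$$
In that case all $n'$ held-out rows miss $\{f>T\}$ with probability at most $e^{-\Lambda/4}=o(1)$.

The test runs in polynomial time, and its two errors sum to at most $0.35+o(1)$. This contradicts the hypothesis. In the partite case of (a), every mean of $p$ has norm at most $\sqrt2R=20\sqrt\Lambda$, which proves the last assertion of the theorem. ∎

## References

1. J. Acharya, A. Jafarpour, A. Orlitsky, A. T. Suresh. Near-optimal-sample estimators for spherical Gaussian mixtures. NIPS 2014. arXiv:1402.4746.
2. H. Ashtiani, S. Ben-David, N. Harvey, C. Liaw, A. Mehrabian, Y. Plan. Near-optimal sample complexity bounds for robust learning of Gaussian mixtures via compression schemes. *J. ACM* 67 (2020). arXiv:1710.05209.
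3. M. Brennan, G. Bresler. Reducibility and statistical-computational gaps from secret leakage. COLT 2020. arXiv:2005.08099.
4. T. T. Cai, Z. Ma, Y. Wu. Sparse PCA: optimal rates and adaptive estimation. *Ann. Statist.* 41 (2013), 3074–3110.
5. L. Devroye, G. Lugosi. *Combinatorial Methods in Density Estimation*. Springer, 2001.
6. P. Diaconis, D. Freedman. Finite exchangeable sequences. *Ann. Probab.* 8 (1980).
7. I. Diakonikolas, D. M. Kane. Small covers for near-zero sets of polynomials and learning latent variable models. FOCS 2020. arXiv:2012.07774.
8. T. N. Do, H. Q. Dao. Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890 (2026).
9. N. Doss, Y. Wu, P. Yang, H. H. Zhou. Optimal estimation of high-dimensional Gaussian location mixtures. *Ann. Statist.* 51 (2023). arXiv:2002.05818.
10. J. Dunagan, S. Vempala. Optimal outlier removal in high-dimensional spaces. *J. Comput. System Sci.* 68 (2004).
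11. B. Even, C. Giraud, N. Verzelen. Computation-information gap in high-dimensional clustering. COLT 2024.
12. H. He, G. Cheng. Sharp proper estimation of fixed-component Gaussian location mixtures in polynomial time. arXiv:2608.12701 (2026).
13. Z. Ma, Y. Wu. Computational barriers in minimax submatrix detection. *Ann. Statist.* 43 (2015).
14. S. Vempala, G. Wang. A spectral algorithm for learning mixture models. *J. Comput. System Sci.* 68 (2004).
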